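\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\newlist{paragraphlist}{enumerate}{1}
\setlist[paragraphlist,1]{leftmargin=*,label={\bfseries \arabic*}}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\eps{\varepsilon}
\def\lam{\lambda}
\def\pt{\partial}
\def\Om{\Omega}
\def\qed{ Q.E.D. }
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Hodge-Riemann inequalities for mixed volumes of arbitrary convex bodies.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alesker obtained a quadratic inequality for mixed volumes of smooth centrally symmetric convex bodies from the Hodge-Riemann relations in degree two. Bernig, Kotrbat\'y, and Wannerer extended it to all degrees, under regularity assumptions on all the bodies. We show that only one reference body, assumed to have non-empty interior, needs a restriction: the inequalities hold in all degrees, for every choice of the other bodies, if and only if its normal cones have dimension at most three. We also find the equality cases when this body has a ball as a summand.
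\end{abstract}

\section{Introduction.}\label{S:intro}
\begin{paragraphlist}
\item Let $n\geq 4$ and let $B\subset\RR^n$ be the unit Euclidean ball. Alesker proved in \cite{A}, Theorem 1.1(3), that the equality of mixed area measures
\begin{equation}\label{E:meas}
S(K_1,K_2,C_0,\dots,C_{n-4},\cdot)=S(L_1,L_2,C_0,\dots,C_{n-4},\cdot)
\end{equation}
implies the inequality
\begin{multline}\label{E:alesker}
V(K_1[2],K_2[2],C_1,\dots,C_{n-4})+V(L_1[2],L_2[2],C_1,\dots,C_{n-4})\\
\geq 2V(K_1,K_2,L_1,L_2,C_1,\dots,C_{n-4}),
\end{multline}
provided all $C_l$ equal $B$, and $K_i,L_i$ are centrally symmetric and of class $C^\infty_+$ (smooth boundary with positive curvature). The purpose of this paper is to determine for which $C_0$ this implication, and its analogues of higher degree, hold with no assumption on the other bodies.

A convex body is a non-empty compact convex set. We use formal homogeneous polynomials with real coefficients whose variables are convex bodies. For a polynomial of degree $n$ we define $V$ by linearity from $V(A_1\cdots A_n):=V(A_1,\dots,A_n)$. For a polynomial $\psi$ of degree $p$ we write $\psi\equiv0$ if
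$$V(\psi M_1\cdots M_{n-p})=0\quad\mbox{for all convex bodies }M_1,\dots,M_{n-p}.$$
By convention this always holds for $p>n$. Our main result is as follows.

\begin{theorem}\label{T:main}
Let $n\geq4$ and let $C_0\subset\RR^n$ be a convex body with non-empty interior.

(1) Assume that every normal cone of $C_0$ has dimension at most $3$. Let $1\leq k\leq n/2$, and let
$$\phi=\sum_i c_iA^i_1\cdots A^i_k,\qquad \Theta=C_1\cdots C_{n-2k},$$
where $c_i\in\RR$ and $A^i_j,C_1,\dots,C_{n-2k}$ are arbitrary convex bodies. If $\phi C_0\Theta\equiv0$ then
\begin{equation}\label{E:HR}
(-1)^kV(\phi^2\Theta)\geq0.
\end{equation}
In particular (\ref{E:meas}) implies (\ref{E:alesker}) for all convex bodies $K_i,L_i,C_1,\dots,C_{n-4}$.

(2) (a) If in part (1) the body $C_0$ has a ball of positive radius as a Minkowski summand, then equality in (\ref{E:HR}) holds if and only if $\phi\Theta\equiv0$.

(b) If each of $C_0,\dots,C_{n-2k}$ has such a summand, then equality holds if and only if $\phi\equiv0$.

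(3) If some normal cone of $C_0$ has dimension at least $4$, then there are convex bodies $K_i,L_i,C_1,\dots,C_{n-4}$ which satisfy (\ref{E:meas}) and violate (\ref{E:alesker}).
\end{theorem}

The inequality (\ref{E:alesker}) is the case $\phi=K_1K_2-L_1L_2$ of (\ref{E:HR}).

\begin{remark}
(1) Part (1) applies to every body with $C^1$ boundary. For $n=4$ its assumption says that $C_0$ has no vertex. Part (2)(a) applies to every body with $C^2$ boundary, and to the outer parallel bodies of any convex body.

(2) The assumption of non-empty interior cannot be dropped. Take a planar disk $C_0\subset\RR^4$, $k=1$, $\Theta=C_0^2$, and $\phi=B$.

(3) The conclusion of part (2)(a) is false under the assumption of part (1) alone, see Remark \ref{R:null}. We do not know whether it holds for every $C_0$ whose normal cones have dimension at most $2$, or even for every $C_0$ with $C^1$ boundary.
\end{remark}

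\item For $k=1$, (\ref{E:HR}) is the Alexandrov-Fenchel inequality; see \cite{S}, Section 7.6, and \cite{XZ} for its equality cases. For all $k$ it was proved by McMullen \cite{M} when all the bodies are strongly isomorphic simple polytopes. Van Handel \cite{vH} showed by an example that it fails for general convex bodies.

Kotrbat\'y \cite{K} conjectured Hodge-Riemann relations for smooth valuations. For balls as reference bodies he proved them in the even case, which is the case behind (\ref{E:alesker}). The parity assumption was removed by Kotrbat\'y and Wannerer \cite{KW2}. When all $C_l$ are balls, their theorem extends to arbitrary $A^i_j$ by averaging over rotations. The other two parts of Alesker's theorem concern the product of valuations. They were generalized in \cite{KW1} and are not discussed here.

The strongest earlier result known to us is due to Bernig, Kotrbat\'y, and Wannerer \cite{BKW}. They prove (\ref{E:HR}), with the equality case $\phi\equiv 0$, when all $C_l$ are of class $C^\infty_+$ and all $A^i_j$ have support functions of class $C^{1,1}$. Theorem \ref{T:main} contains this statement, and its proof does not use it. The difficulty in removing regularity is that approximation destroys the hypothesis $\phi C_0\Theta\equiv0$. Our condition on normal cones resembles the semismallness condition of de Cataldo and Migliorini \cite{dCM}, whose analogue here would be dimension at most $2$.

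\item The proof uses $L^2$ Hodge theory on $(\CC^*)^N$. K\"ahler metrics on this manifold were applied to mixed volumes by Gromov \cite{G1}, and complete ones by Wang \cite{W1}, both for $k=1$. We take as potential the logarithmic Laplace transform of a convex body, whose self-concordance is known from the work of Bubeck and Eldan \cite{BE}. In this metric the currents defined by non-smooth support functions are uniformly locally bounded, so the given bodies need not be approximated.

We then let the K\"ahler class tend to infinity in the direction of $C_0$. The variation formula for the Hodge norm is the curvature computation of Griffiths and Schmid \cite{Sch}; see also \cite{W2}. The treatment of $\Theta$ is modelled on the projective bundle argument of Bloch and Gieseker \cite{BG} and on the descent lemma of \cite{CKS}. The main estimates are Lemmas \ref{L:tail} and \ref{L:core}.

\item Section \ref{S:background} collects standard facts. Section \ref{S:proof} contains the proofs. The three parts of Theorem \ref{T:main} are Theorems \ref{T:ineq}, \ref{T:equality}, and \ref{T:converse}.
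\end{paragraphlist}

\section{Background.}\label{S:background}
We write $X\lesssim Y$ if $X\leq cY$, where $c$ depends only on the dimension and on the quantities shown as subscripts. We write $X\asymp Y$ if $X\lesssim Y\lesssim X$. The value of a quadratic form $g$ on a vector $v$ is denoted by $g[v]$, and $I$ is the Euclidean form.
\begin{paragraphlist}
\item For convex geometry we refer to \cite{S}. We identify a body $A$ with its support function $h_A$, so that differences of bodies make sense. If $K_1,\dots,K_j$ lie in a $j$-dimensional subspace $E$, then by \cite{S}, Theorem 5.3.1,
\begin{equation}\label{E:proj}
\binom nj V(K_1\cdots K_jM_1\cdots M_{n-j})=V_E(K_1,\dots,K_j)\,V_{E^\perp}(M_1|E^\perp,\dots,M_{n-j}|E^\perp),
\end{equation}
where the bar denotes orthogonal projection.

We write $A\preceq\Om$ if $A$ is a summand of a positive multiple of $\Om$. A {\itshape smooth homogeneous function} is a 1-homogeneous function $f$ which is $C^\infty$ outside the origin. For such $f$ the functions $c|x|\pm f$ are support functions as soon as $c$ bounds the Hessian $\nabla^2f$ on the unit sphere. Hence $f$ is a difference of bodies $\preceq B$. Bodies with smooth support functions are dense in the Hausdorff metric.

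\item Consider the manifold $\CC^N/i\mathbb Z^N$ with coordinates $\zeta=x+i\vartheta$. All forms and currents will be independent of $\vartheta$, and we regard them as objects on $\RR^N$. We normalize $dd^c$ so that $(dd^cw)^N=N!\det(\nabla^2w)\,dx$.

For convex functions $w_j$ the closed current $dd^cw_1\wedge\dots\wedge dd^cw_p$ is defined by Bedford-Taylor theory (\cite{D}, Chapter III, \S3). It has measure coefficients. It is local, symmetric, multilinear, and weakly continuous under locally uniform convergence, and it extends to differences of convex functions. By the Chern-Levine-Nirenberg inequality, if $|w_j|\leq1$ on the unit ball then its mass on the ball of radius $1/2$ is $\lesssim1$. For $p=N$ it is $N!$ times the mixed real Monge-Amp\`ere measure.

For a polynomial $\psi$ in convex bodies let $T_\psi$ be the current obtained by replacing every $A$ with $dd^ch_A$. In degree $N$ one has $T_\psi=N!\,V(\psi)\delta_0$.

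\item Let $\omega$ be a K\"ahler form, $L=\omega\wedge\cdot$, and let $\Lambda$ be the adjoint of $L$. We recall some linear algebra (\cite{D}, Chapter VI). Let $\theta$ be a real $(1,1)$-form with eigenvalues $\theta_j$ with respect to $\omega$. In a diagonalizing frame the operator $[\Lambda,\theta\wedge\cdot]$ multiplies $d\zeta_J\wedge d\bar\zeta_{J'}$ by $\sum_j\theta_j-\sum_{j\in J}\theta_j-\sum_{j\in J'}\theta_j$. Therefore
\begin{gather}
[\Lambda,L]=N-2p\ \mbox{ on $(p,p)$-forms},\qquad [\Lambda,\theta]\geq-\tr_\omega\theta\ \mbox{ if }\theta\geq0,\label{E:trace}\\
\frac d{d\tau}\Big|_{\tau=0}\,|\gamma|^2_{\omega+\tau\theta}\,dV_{\omega+\tau\theta}=\langle[\Lambda,\theta]\gamma,\gamma\rangle\,dV_\omega.\label{E:pointvar}
\end{gather}
The Lefschetz decomposition and the pointwise Hodge-Riemann relations give, for a real square integrable $(p,p)$-form $\gamma$ with $p\leq N/2$,
\begin{equation}\label{E:pointHR}
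\|\gamma\|^2\leq\frac{(-1)^p}{(N-2p)!}\int\gamma^2\wedge\omega^{N-2p}+c_N\|\omega^{N-2p+1}\wedge\gamma\|^2.
\end{equation}
Indeed, the integral term gives exactly the squared norm of the primitive part of $\gamma$, and $\omega^{N-2p+1}$ is injective on the complementary part.

\item Assume that $\omega$ is complete. We use the following facts (\cite{D}, Chapter VIII, and \cite{G2}). The Laplacian $\Delta=2\Delta_\pt=2\Delta_{\bar\pt}$ is essentially self-adjoint on compactly supported forms. Harmonic $L^2$-forms are $\pt$- and $\bar\pt$-closed. The orthogonal projection $\Pi$ onto them preserves bidegree and commutes with $L$, $\Lambda$, and the Hodge star.

The space of closed $L^2$-forms, modulo the closure of the differentials of compactly supported forms, is identified by $\Pi$ with the space of harmonic forms. Let $H^p$ be its subspace of classes of real $(p,p)$-forms, and let $H=\bigoplus_pH^p$. This space does not change if $\omega$ is replaced with a K\"ahler form lying between two positive multiples of $\omega$. Bounded closed real $(1,1)$-forms act on $H$ by commuting bounded operators. The pairing $\int yy'$ is well defined and non-degenerate, and $|\int yy'|\leq\|y\|\|y'\|$. Here $\|y\|$ is the {\itshape Hodge norm}, that is, the norm of the harmonic representative. By the Lefschetz decomposition it is determined by the pairing and by the operator $L$ on $H$.
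\end{paragraphlist}

\section{Proof of the main results.}\label{S:proof}
\begin{paragraphlist}
\item We first attach a metric to a convex body $\Om\subset\RR^N$. Put
$$u_\Om(x)=\log\int_\Om e^{\langle x,a\rangle}da,\qquad g_\Om=\nabla^2u_\Om,\qquad \Om_x=\{a\in\Om\mid\langle x,a\rangle\geq h_\Om(x)-1\},$$
where $da$ is the Lebesgue measure on the affine hull of $\Om$. Let $\rho_x(v)=h_{\Om_x}(v)+h_{\Om_x}(-v)$ be the width of the cap $\Om_x$.

\begin{lemma}\label{L:metric}
(1) $g_\Om(x)[v]\asymp\rho_x(v)^2$, and $|\pt_v^ju_\Om(x)|\lesssim_j\rho_x(v)^j$ for $j\geq2$. In particular $g_\Om(x)[x]\lesssim1$.

(2) $g_{\Om+\Om'}\asymp g_\Om+g_{\Om'}$, and $g_\Om\lesssim g_{\lam\Om}\lesssim\lam^2g_\Om$ for $\lam\geq1$.

(3) If $\rho_x(v)\leq1$ then $h_\Om(x+v)+h_\Om(x-v)-2h_\Om(x)\leq2$.

(4) $|u_\Om-h_\Om|\lesssim_\Om\log(2+|x|)$. If $\Om$ has non-empty interior then $g_{t\Om}(x)\gtrsim_\Om(|x|+1/t)^{-2}I$ for $t>0$.
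\end{lemma}
{\bf Proof.} Fix $x$. A translation of $\Om$ adds the same linear function to $u_\Om$ and $h_\Om$, so we may assume that $0\in\Om$ and $h_\Om(x)=0$. By convexity
\begin{equation}\label{E:caps}
\{a\in\Om\mid\langle x,a\rangle\geq-b\}\subset b\,\Om_x\quad\mbox{for }b\geq1.
\end{equation}
Let $\mu$ be the probability measure on $\Om$ with density proportional to $e^{\langle x,a\rangle}$. Summing over the layers $-b\leq\langle x,a\rangle\leq1-b$, $b=1,2,\dots$, we get
$$e^{u_\Om(x)}\asymp\vol(\Om_x),\qquad \int|\langle v,a\rangle|^jd\mu\lesssim_j\rho_x(v)^j.$$
The derivatives $\pt_v^ju_\Om(x)$ are the cumulants of $\langle v,\cdot\rangle$ under $\mu$, which gives the upper bounds in (1). Next, $\mu$ dominates a fixed multiple of the uniform probability measure on $\Om_x$. Under the latter, $\langle v,\cdot\rangle$ has density at most $N/\rho_x(v)$ by Brunn's concavity theorem, so its variance is $\gtrsim\rho_x(v)^2$. Since $\rho_x(x)\leq1$, (1) follows.

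Normalize $\Om'$ in the same way. Part (2) follows from (1) and the inclusions
$$(\Om+\Om')_x\subset\Om_x+\Om'_x\subset2(\Om+\Om')_x,\qquad\Om_x\subset(\lam\Om)_x\subset\lam\Om_x.$$
In (3), if $a\in\Om$ and $\langle x,a\rangle=-b$, then $|\langle v,a\rangle|\leq\max(1,b)$ by (\ref{E:caps}). Hence $h_\Om(x\pm v)\leq1$. Part (4) follows from $\Om_x\supset(1+|x|\operatorname{diam}\Om)^{-1}\Om$ and the same inclusion for $t\Om$. \qed

\item Let $\Om$ have non-empty interior. Put $E_x=\{x+v\mid g_\Om(x)[v]\leq c^2\}$, where $c>0$ is a small dimensional constant. By Lemma \ref{L:metric}(1) and polarization, $g_\Om$ varies by at most a factor $2$ on $E_x$. Moreover, in linear coordinates orthonormal for $g_\Om(x)$, each derivative of $g_\Om$ is bounded on $E_x$ independently of $x$. Thus $dd^cu_\Om$ is a complete K\"ahler form. Its volume is finite, because $\nabla u_\Om$ is injective with values in $\Om$. Let $H$ be the corresponding space; it contains the class $1$.

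Choose ellipsoids $E_j=E_{x_j}$ with bounded overlap such that the concentric halves $\frac12E_j$ cover $\RR^N$. Interior elliptic estimates give
\begin{equation}\label{E:meanvalue}
\sum_j\vol_{g_\Om}(E_j)\sup_{\frac12E_j}|\xi|^2\lesssim\|\xi\|^2\quad\mbox{for harmonic }\xi.
\end{equation}

Let $f$ be a difference of bodies $\preceq\Om$. A {\itshape potential} of $f$ is a smooth function $w$ such that $dd^cw$ is bounded and $w-f=O(\log(2+|x|))$. By Lemma \ref{L:metric}, $u_A$ is a potential of $A$ whenever $A\preceq\Om$.

\begin{lemma}\label{L:action}
Let $\psi$ be a homogeneous polynomial in bodies $\preceq\Om$. Replace every factor by $dd^c$ of any of its potentials. The action of the resulting form on $H$ depends only on the current $T_\psi$. If $\psi$ has degree $N$, the integral of this form is $N!\,V(\psi)$.
\end{lemma}
{\bf Proof.} Let $A\preceq\Om$. The second differences of a summand do not exceed those of the sum. So by Lemma \ref{L:metric}(3), on each $E_x$ the function $h_A$ differs from an affine function by an amount bounded independently of $x$. A potential $w$ is the difference of the convex functions $w+c'u_\Om$ and $c'u_\Om$, for large $c'$, and these have the same property.

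Let $T$ be any product of $dd^c$ of such support functions and potentials. The Chern-Levine-Nirenberg inequality, in coordinates in which $E_j$ is the unit ball, bounds the mass of $T$ on $\frac12E_j$ by a constant times $\vol_{g_\Om}(E_j)$. By (\ref{E:meanvalue}), for harmonic $\xi,\xi'$ the current $T\wedge\xi\wedge\xi'$ has finite total mass.

Put $\chi_R=\chi(R^{-1}\log(1+|x|^2))$, where $\chi$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. By Lemma \ref{L:metric}(4), $|dd^c\chi_R|=O(1/R)$. If $w$ is a potential of $A$, then $w-h_A=O(R)$ on the support of $\chi_R$. Hence
$$\int\chi_R\,dd^c(w-h_A)\wedge T\wedge\xi\wedge\xi'=\int(w-h_A)\,dd^c\chi_R\wedge T\wedge\xi\wedge\xi'$$
tends to $0$ as $R\to\infty$, since the support of $dd^c\chi_R$ escapes to infinity. Replacing the factors one at a time, we see that the pairing of our form with $\xi\wedge\xi'$ equals $\int T_\psi\wedge\xi\wedge\xi'$. This proves the first claim. For the second take $\xi=\xi'=1$. \qed

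From now on $\psi$ also denotes this operator on $H$, and its value on $1$. Call a K\"ahler form $dd^cu$ {\itshape admissible} for $\Om$ if $u$ is a potential of $\Om$ and $\nabla^2u$ is bounded below by a positive multiple of $g_\Om$. All admissible forms induce the same operator $L=\Om$, and hence the same Hodge norm on $H$. We note three consequences.

First, if $\Om\preceq\Om'\preceq\Om$ then $\Om$ and $\Om'$ define the same space $H$, in general with different norms. Second, Lemma \ref{L:metric}(2) bounds the operator norm of a summand:
\begin{equation}\label{E:opnorm}
\|Ay\|\lesssim\|y\|\quad\mbox{if $A$ is a summand of }\Om.
\end{equation}
Third, let $K_j,K_j'\preceq\Om$ converge to the same body. Then the classes $K_j-K_j'\in H^1$ satisfy
\begin{equation}\label{E:cont}
\|K_j-K_j'\|\to0.
\end{equation}
This follows from (\ref{E:pointHR}) with $p=1$ and the continuity of mixed volumes, since $H^N$ is spanned by $\Om^N$.

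\begin{lemma}\label{L:numerical}
If $\psi\equiv0$ in $\RR^n$ then $T_\psi=0$.
\end{lemma}
{\bf Proof.} Let $p$ be the degree of $\psi$. The case $p\geq n$ is clear, so let $p<n$. The coefficient matrix of $T_\psi$ takes values in the span of the $p$th exterior powers of real symmetric matrices. This space is spanned by the tensors $e\otimes e$, where $e$ is a real decomposable $p$-vector. So it suffices to show that the diagonal coefficient corresponding to each $p$-dimensional subspace $F$ vanishes. Up to a constant, this coefficient is the integral over $a\in F^\perp$ of the corresponding combination of mixed Monge-Amp\`ere measures of the restrictions $h_A|_{a+F}$. This is clear for smooth convex functions and extends by continuity.

Let $a\ne0$ and $E=F+\RR a$. The subdifferential of $h_A|_{a+F}$ at $v$ is the projection to $F$ of the face of $A|E$ with normal $v$. Therefore the Monge-Amp\`ere measure of $h_A|_{a+F}$ is obtained from the surface area measure of $A|E$ in $E$ by multiplying by $\max(\langle\cdot,a/|a|\rangle,0)$ and projecting centrally to $a+F$. It remains to see that the combination of mixed area measures in $E$ given by $\psi$ vanishes. This follows from $\psi\equiv0$ and (\ref{E:proj}), on taking for the $M_j$ segments spanning $E^\perp$ and one arbitrary body in $E$. \qed

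\item We need two general properties of these metrics.

\begin{lemma}\label{L:commutator}
Let $\omega=dd^cu$ be admissible, with $\nabla^2u(x)[x]\leq M$ for all $x$. Then for every bounded smooth real function $\kappa$ the commutator $[\Pi,\kappa]$ has $L^2$ operator norm $\lesssim_M\sup|d\kappa|$.
\end{lemma}
{\bf Proof.} Let $\iota'$ and $\iota''$ be the contractions with $\sum x_j\pt/\pt\zeta_j$ and with its conjugate. Their norms are $\lesssim\sqrt M$. Let $\mathcal E=\sum x_j\pt/\pt x_j$ act on the coefficients of forms. On $(p,p')$-forms independent of $\vartheta$ one has
$$\pt\iota'+\iota'\pt=\tfrac12(\mathcal E+p),\qquad\bar\pt\iota''+\iota''\bar\pt=\tfrac12(\mathcal E+p').$$
Subtracting, and pairing with a compactly supported form $\gamma$, we get
$$|p-p'|\,\|\gamma\|^2\lesssim_M\|\gamma\|\,\langle\Delta\gamma,\gamma\rangle^{1/2}.$$
Thus $\Delta\geq c_M>0$ if $p\ne p'$. If $p=p'$, it follows that
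$$\|\Delta\gamma\|^2=2\langle\Delta\pt\gamma,\pt\gamma\rangle+2\langle\Delta\pt^*\gamma,\pt^*\gamma\rangle\geq c_M\langle\Delta\gamma,\gamma\rangle.$$
So the spectrum of $\Delta$ lies in $\{0\}\cup[c_M,\infty)$. For harmonic $\xi$ this gives
$$c_M\|(1-\Pi)\kappa\xi\|^2\leq\|d(\kappa\xi)\|^2+\|d^*(\kappa\xi)\|^2\leq\sup|d\kappa|^2\,\|\xi\|^2.$$
We have bounded $(1-\Pi)\kappa\Pi$, and $[\Pi,\kappa]$ is the difference between its adjoint and itself. \qed

\begin{lemma}\label{L:variation}
Let $\Om_t=\Om_0+tP$, $t\geq1$, be bodies with non-empty interior, and let $\|\cdot\|_t$ be their Hodge norms. Let $y\in H^p$ and $b(t)=\|y\|_t^2$.

(1) The function $b$ is smooth and grows at most polynomially. Let $\beta$ be the harmonic representative of $y$ for a form $\omega$ admissible for $\Om_t$, and let $\theta$ be $dd^c$ of a potential of $P$. Then
$$b'(t)=\int\langle[\Lambda,\theta]\beta,\beta\rangle\,dV_\omega.$$

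(2) For $a>0$ one has $(\log(b+a))''\geq-\|Py\|_t^2/a$. If $Py=0$ then $b$ is non-increasing.

(3) If $P^2y=0$ then $\|Py\|_t\to0$ as $t\to\infty$.
\end{lemma}
{\bf Proof.} For small $\tau$ the form $\omega+\tau\theta$ is admissible for $\Om_{t+\tau}$. The $L^2$ inner products depend smoothly on $\tau$ in operator norm, hence so do the quotient inner products on $H$. Since $\beta$ minimizes the norm in its class, (\ref{E:pointvar}) gives the formula in (1). As $L$ and $\Lambda$ preserve harmonic forms, it can be written on $H$ as
$$\frac d{dt}\langle y,y'\rangle_t=\langle Jy,y'\rangle_t,\qquad J=[\Lambda,P]=J^*.$$
By (\ref{E:opnorm}) the operators $P$ and $J$ have norm $\lesssim1/t$. This gives polynomial growth.

Since $P$ commutes with $L$, (\ref{E:trace}) gives $[J,L]=[[\Lambda,L],P]=-2P$. Taking adjoints, $[\Lambda,J]=-2P^*$. Differentiating the identity $\langle\Lambda y,y'\rangle_t=\langle y,Ly'\rangle_t$, and using $L'=P$, we find $\Lambda'=[\Lambda,J]+P^*=-P^*$. Hence
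$$b''=\|Jy\|^2+\|P^*y\|^2-\|Py\|^2.$$
Since $(b')^2\leq b\|Jy\|^2$, we obtain for $y\neq 0$ and $a\geq0$
\begin{equation}\label{E:curv}
(\log(b+a))''\geq\frac{\|P^*y\|^2-\|Py\|^2}{b+a}.
\end{equation}
A convex function bounded above by $O(\log t)$ as $t\to\infty$ is non-increasing. This proves (2).

For (3) assume $y_1=Py\ne0$ and put $b_1=\|y_1\|_t^2$. Then $b_1=\langle y,P^*y_1\rangle$, so $\|P^*y_1\|^2\geq b_1^2/b$. By (\ref{E:curv}), $(\log b)''\geq-b_1/b$ and $(\log b_1)''\geq b_1/b$. Thus $\log(bb_1)$ is convex, and hence non-increasing. Since $b_1\lesssim b/t^2$, we get $b_1^2\lesssim bb_1/t^2\to0$. \qed

\item We now fix the data of Theorem \ref{T:main}(1), so that $\phi C_0\Theta\equiv0$. From here on constants may depend on these data, but never on the parameters $s,t,\eps$ introduced below.

Put $r=n-2k$, $N=n+r$, and $m=k+r=N/2$. We write points of $\RR^N=\RR^n\times\RR^r$ as $(x,z)$, and identify $\RR^n$ with $\RR^n\times\{0\}$. Define
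$$\Gamma=\operatorname{conv}\Big(\{0\}\cup\bigcup_{l=1}^rC_l\times\{e_l\}\Big),\qquad Z=\prod_{l=1}^r(\Gamma-C_l).$$
For $r=0$ this means $\Gamma=\{0\}$ and $Z=1$. Let $D$ be the Minkowski sum of $B$, all the $A^i_j$, and $C_1,\dots,C_r$. The bodies
$$\Om_{s,t}=D+t(C_0+s\Gamma),\qquad s,t\geq1,$$
have non-empty interior in $\RR^N$ and define the same space $H$. Denote their Hodge norms by $\|\cdot\|_{s,t}$. Below, $\psi$ is a homogeneous polynomial in bodies $A\subset\RR^n$ with $A\preceq D+C_0$. Its current on $\RR^N$ is the pull-back of its current on $\RR^n$. So if $\psi\equiv0$ in $\RR^n$, then $\psi$ acts on $H$ by zero, by Lemmas \ref{L:action} and \ref{L:numerical}.

We claim that
\begin{equation}\label{E:Z}
\Gamma Z=0,\qquad\int\psi Z^2=(-1)^rn!\,V(\psi\Theta)\quad\mbox{if }\deg\psi=2k.
\end{equation}
Put $w_0=0$ and $w_l=h_{C_l}(x)+z_l$ for $l\geq 1$. Then $h_\Gamma=\max_lw_l$, and $T_{\Gamma Z}$ is the limit, as $a\downarrow0$, of
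$$\bigwedge_{l=0}^rdd^c\big(\max(h_\Gamma,w_l+a)-w_l\big).$$
The $l$th function is constant on the open set $\{w_l+a>h_\Gamma\}$, and these sets cover $\RR^N$. So the product vanishes, and $\Gamma Z=0$. It follows that $Z^2=(-1)^r\Theta Z$. A product of more than $n$ bodies in $\RR^n$ acts by zero, so $\int\psi\Theta Z=N!\,V(\psi\Theta\Gamma^r)$. By (\ref{E:proj}) this equals $n!\,V(\psi\Theta)$, because $\Gamma$ projects onto the standard simplex in $\RR^r$.

By $\Gamma Z=0$ and Lemma \ref{L:variation}(2), the norm $\|\psi Z\|_{s,t}$ is non-increasing in $s$. Put
$$\nu_t(\psi)=\lim_{s\to\infty}\|\psi Z\|_{s,t}.$$

\begin{lemma}\label{L:nu}
(1) If $\psi\Theta\equiv0$ then $\nu_t(\psi)=0$.

(2) If $\psi C_0\Theta\equiv0$ then $\nu_t(\psi)$ is non-increasing in $t\geq1$, and the above limit is locally uniform in $t>1$.
\end{lemma}
{\bf Proof.} (1) Write $Z=\Gamma Y+(-1)^r\Theta$ with a polynomial $Y$. Then $\psi Z=\Gamma\psi Y$ and $\Gamma^2\psi Y=0$ in $H$. Apply Lemma \ref{L:variation}(3) in the variable $s$.

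(2) We have $(C_0+s\Gamma)\psi Z=C_0\psi Z$. By (1) the norm of this class decreases to $0$ as $s\to\infty$. By Dini's theorem the convergence is locally uniform in $t$. Lemma \ref{L:variation}(2), in the variable $t$, now shows that $\log(\nu_t(\psi)^2+a)$ is convex for every $a>0$. Since $\nu_t(\psi)\leq\|\psi Z\|_{1,t}$ grows at most polynomially, this function is non-increasing. Being convex, it is continuous for $t>1$, and Dini's theorem applies again. \qed

In particular, if $f$ is a difference of bodies $\preceq D$, then
\begin{equation}\label{E:small}
\nu_t(f\phi)\leq\|f\phi Z\|_{1,1}\lesssim\|f\|_{1,1},
\end{equation}
because $\phi Z$ acts on $H$ as a fixed bounded operator.

\item Our goal is to show that $\nu_t(D\phi)\to0$ as $t\to\infty$. We say that an estimate holds {\itshape for large $s$} if for each $t_0\geq2$ there is $s_0$ such that it holds for all $t\in[t_0,2t_0]$ and $s\geq s_0$.

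For $0<\eps\leq1$ we use the forms
$$\eta=dd^c\big(\eps\,u_D(x/\eps)\big),\qquad\omega=\eta+dd^cu_{t(C_0+s\Gamma)}.$$
By Lemma \ref{L:metric}, $\omega$ is admissible for $\Om_{s,t}$, and Lemma \ref{L:commutator} applies to it with $M$ independent of $s,t,\eps$. Consider the following quadratic forms on $\RR^n$, which depend on $x$:
$$W=\eps^{-1}g_D(x/\eps),\qquad Q=\eps^{-1}g_B(x/\eps),\qquad G=c\,g_{tC_0}(x).$$
The form $W$ corresponds to $\eta$. By Lemma \ref{L:metric}(2) we can fix $c>0$ so that the metric of $\omega$ dominates the pull-back of $W+G$ to $\RR^N$. The same lemma gives
\begin{gather}
Q\lesssim W\lesssim\eps^{-1}I,\qquad W[x]\lesssim\eps,\qquad G\gtrsim(|x|+1/t)^{-2}I,\qquad G[x]\lesssim1,\label{E:WG}\\
Q[v]\asymp\frac{|v^\perp|^2}{\eps+|x|}+\frac{\eps|v|^2}{(\eps+|x|)^2},\label{E:Q}
\end{gather}
where $v^\perp$ is the component of $v$ orthogonal to $x$. Put $q=\tr_\omega Q$. Then $q\lesssim\tr_\omega\eta\leq n$.

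Let $\alpha$ and $\beta$ be the $\omega$-harmonic representatives of $\phi Z$ and $D\phi Z$. By Lemma \ref{L:nu}(2) their norms are $\lesssim1$ for large $s$.

For a smooth homogeneous function $f$ on $\RR^n$ put $f_\eps=\chi(|x|/\eps)f$, where now $\chi$ is smooth, vanishes near $0$, and equals $1$ on $[1,\infty)$. Since $\nabla^2f$ annihilates $x$, (\ref{E:Q}) gives $\pm\nabla^2f_\eps\lesssim_fQ$. Thus $f_\eps$ is a potential of $f$, and $|dd^cf_\eps|\lesssim_fq$. By (\ref{E:cont}), (\ref{E:small}), and Lemma \ref{L:nu}(2), for every $\delta>0$ there is a smooth support function $f$, independent of $\eps$, such that for large $s$
\begin{equation}\label{E:approx}
\|\beta-\Pi(dd^cf_\eps\wedge\alpha)\|=\|(D-f)\phi Z\|_{s,t}\leq\delta.
\end{equation}

The next lemma says that $\beta$ does not escape to infinity in the variable $x$. It uses no assumption on normal cones.

\begin{lemma}\label{L:tail}
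For every $\delta>0$ there is $R$ such that, for every $\eps\in(0,1]$, one has $\int_{|x|>R}|\beta|^2\,dV_\omega\leq\delta^2$ for large $s$.
\end{lemma}
{\bf Proof.} Choose $f$ satisfying (\ref{E:approx}) with $\delta/4$ in place of $\delta$. We express $\nabla^2f$ through the Hessians of small, rapidly oscillating functions.

Fix linear functionals $\ell$ whose squares form a basis of the quadratic forms on $\RR^n$, and put $\sigma_\ell=\ell(x)/|x|$. Expand $|x|\nabla^2f=\sum a_\ell\,\ell^2$; the $a_\ell$ are smooth and 0-homogeneous. Since $\nabla^2f$ annihilates $x$ and $\ell(v^\perp)=|x|\,d\sigma_\ell(v)$, we get
$$\nabla^2f=\sum_\ell a_\ell\,|x|\,d\sigma_\ell^2.$$
For $\sigma=\sigma_\ell$ and a function $\varphi$ of one variable, differentiation gives
$$\nabla^2\big(|x|\varphi(\sigma)\big)=\varphi''(\sigma)\,|x|\,d\sigma^2+\big(\varphi(\sigma)-\sigma\varphi'(\sigma)\big)\nabla^2|x|.$$
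Let $\lam\geq1$, $F=\lam^{-2}|x|\cos\lam\sigma$, and $\tilde F=\lam^{-2}|x|\sin\lam\sigma$. Then
$$|x|\,d\sigma^2=-\cos(\lam\sigma)\nabla^2F-\sin(\lam\sigma)\nabla^2\tilde F+\lam^{-2}\nabla^2|x|.$$
Altogether, for $x\ne0$,
\begin{equation}\label{E:modul}
dd^cf=\sum_jb_j\,dd^cF_j+\lam^{-2}b_0\,dd^c|x|.
\end{equation}
Here the $b_j$ are smooth and 0-homogeneous. The number of terms and $\sup|b_j|$ are bounded independently of $\lam$. On the unit sphere the $F_j$ have uniformly bounded Hessians and tend uniformly to $0$ as $\lam\to\infty$. So $\|F_j\|_{1,1}\to0$ by (\ref{E:cont}).

Let $R\geq2$. Choose a smooth function $0\leq\kappa(x)\leq1$ of $\log|x|/\log R$ which vanishes for $|x|\leq\sqrt R$ and equals $1$ for $|x|\geq R$. By (\ref{E:WG}) and (\ref{E:Q}), for $|x|\geq1$ we have
$$|d\log|x||_\omega\lesssim1,\qquad|db_j|_\omega\lesssim_{f,\lam}|x|^{-1/2}.$$
Hence $|d\kappa|_\omega$ and $|d(\kappa b_j)|_\omega$ are $\lesssim_{f,\lam}1/\log R$ everywhere.

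On the support of $\kappa$ the cut-off in $f_\eps$ and $(F_j)_\eps$ equals $1$. We use Lemma \ref{L:commutator} first to move $\kappa$ inside $\Pi$, and then, after substituting (\ref{E:modul}), to move $\kappa b_j$ outside $\Pi$. For large $s$ we obtain
\begin{align*}
\|\kappa\beta\|&\leq\frac\delta4+\|\Pi(\kappa\,dd^cf\wedge\alpha)\|+\frac{c_f}{\log R}\\
&\leq\frac\delta4+c_f\sum_j\|F_j\phi Z\|_{s,t}+\frac{c_f}{\lam^2}+\frac{c_{f,\lam}}{\log R}.
\end{align*}
By (\ref{E:small}) and Lemma \ref{L:nu}(2) we can fix $\lam$ so that the two middle terms add up to at most $\delta/2$ for large $s$. Then we fix $R$ so that the last term is at most $\delta/4$. Neither choice depends on $\eps$. \qed

The assumption on normal cones enters through the following pointwise estimate.

\begin{lemma}\label{L:core}
There are constants $c_1,c_2>0$ with the following property. Given $\eps\in(0,1]$ and $R'$, for all sufficiently large $t$ and all $s\geq 1$,
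$$2-\tr_\omega\eta\geq\frac{c_1q}{1+|x|}-c_2\eps\qquad\mbox{whenever }|x|\leq R'.$$
\end{lemma}
{\bf Proof.} First we show that the $n-3$ largest eigenvalues of $G$ tend to infinity with $t$, uniformly for $|x|\leq R'$. Otherwise there are $t_j\to\infty$, points $x_j\to x$, and four-dimensional subspaces $U_j\to U_\infty$ on which the forms $g_{t_jC_0}(x_j)$ are uniformly bounded. By Lemma \ref{L:metric}(1),(3) there is $\rho>0$ such that
$$h_{C_0}(x_j+v)+h_{C_0}(x_j-v)-2h_{C_0}(x_j)\leq2/t_j\quad\mbox{for }v\in U_j,\ |v|\leq\rho.$$
In the limit, the second difference at $x$ vanishes for $v\in U_\infty$, $|v|\leq\rho$. Take $a\in C_0$ with $\langle x,a\rangle=h_{C_0}(x)$. Then $h_{C_0}(x\pm v)=\langle x\pm v,a\rangle$ for these $v$. So the normal cone at $a$ has dimension at least $4$, a contradiction.

Next we show that, for large $t$, one has $W\lesssim\eps G$ on a subspace of codimension at most $2$. Let $t\geq1/\eps$. If $|x|\leq\eps$, this holds on all of $\RR^n$ by (\ref{E:WG}). Let $|x|\geq\eps$, and let $U$ be spanned by eigenvectors of $G$ for its $n-3$ largest eigenvalues. For large $t$ we have $W\leq\eps G$ on $U$. Write $x=x'+x''$ with $x'\in U$ and $x''\perp U$. Since $G[x']\leq G[x]\lesssim1$, we have $|x'|\leq\eps/2$ for large $t$, and so $|x''|\geq|x|/2$. By (\ref{E:WG}),
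$$G[x'']\gtrsim1,\qquad W[x'']\leq2W[x]+2W[x']\lesssim\eps.$$
As $x''$ is $G$-orthogonal to $U$, the subspace $U\oplus\RR x''$ has the required property.

Choose a basis $v_1,\dots,v_n$ which is orthonormal for $W+G$ and diagonalizes $W$, with eigenvalues $1\geq\mu_1\geq\dots\geq\mu_n\geq0$. We have just shown that $\mu_3\lesssim\eps$. Since the metric of $\omega$ dominates the pull-back of $W+G$,
$$\tr_\omega\eta\leq\sum_j\mu_j,\qquad q\leq\sum_jQ[v_j].$$
By (\ref{E:WG}) and (\ref{E:Q}) we have both $Q\lesssim W$ and $Q\lesssim(1+|x|)G$. We use the second bound for $j=1,2$, where $G[v_j]=1-\mu_j$, and the first for $j\geq3$. This gives
$$q\lesssim(1+|x|)(2-\mu_1-\mu_2)+\eps.$$
Together with $\tr_\omega\eta-\mu_1-\mu_2\lesssim\eps$, this proves the lemma. \qed

\begin{lemma}\label{L:vanish}
$\nu_t(D\phi)\to0$ as $t\to\infty$.
\end{lemma}
{\bf Proof.} Let $\delta>0$ and choose $f$ as in (\ref{E:approx}). All integrals below are taken with respect to $dV_\omega$. We have $\Pi\beta=\beta$, $|dd^cf_\eps|\lesssim_fq$, and $q^2\lesssim q$. So the Cauchy-Schwarz inequality gives, for large $s$,
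$$\|\beta\|^2\leq\delta\|\beta\|+|\langle dd^cf_\eps\wedge\alpha,\beta\rangle|\leq\delta\|\beta\|+c_f\Big(\int q|\beta|^2\Big)^{1/2}.$$
Put $\delta'=(\delta/c_f)^2$. We will choose $\eps$, $t$, and a large $s$ so that $\int q|\beta|^2\leq\delta'$. Then $\nu_t(D\phi)^2\leq\|\beta\|^2\lesssim\delta$. Since $\nu_t(D\phi)$ is non-increasing, this suffices.

By Lemma \ref{L:tail} fix $R$, independent of $\eps$, so that $\int_{|x|>R}q|\beta|^2\leq\delta'/2$ for large $s$. Let $b(t)=\|D\phi Z\|^2_{s,t}$. The form $\omega-\eta$ represents $t(C_0+s\Gamma)$, and $\beta$ has bidegree $(m+1,m+1)$ with $N=2m$. Lemma \ref{L:variation}(1) and (\ref{E:trace}) give
$$-tb'(t)=-\int\langle[\Lambda,\omega-\eta]\beta,\beta\rangle\geq\int(2-\tr_\omega\eta)|\beta|^2.$$
Hence, by Lemma \ref{L:core}, for any $R'\geq R$ and all sufficiently large $t$,
\begin{equation}\label{E:final}
\frac{c_1}{1+R}\int_{|x|\leq R}q|\beta|^2\leq|tb'(t)|+c_2\eps\|\beta\|^2+n\int_{|x|>R'}|\beta|^2.
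\end{equation}
Put $\delta''=c_1\delta'/(6(1+R))$. Fix $\eps$, and fix $R'$ by Lemma \ref{L:tail}, so that each of the last two terms is at most $\delta''$ for large $s$. Since $\nu_t(D\phi)$ is monotone, we can fix $t_0$ so large that (\ref{E:final}) holds for $t\geq t_0$ and
$$\nu_{t_0}(D\phi)^2-\nu_{2t_0}(D\phi)^2<\delta''/2.$$
For every sufficiently large $s$, the mean value theorem then gives $t\in[t_0,2t_0]$ with
$$|tb'(t)|\leq2|b(t_0)-b(2t_0)|\leq\delta''.$$
For these parameters (\ref{E:final}) yields $\int_{|x|\leq R}q|\beta|^2\leq\delta'/2$. \qed

\item We can now prove the three parts of the main theorem.

\begin{theorem}\label{T:ineq}
Under the assumptions of Theorem \ref{T:main}(1),
$$(-1)^kn!\,V(\phi^2\Theta)\geq\lim_{t\to\infty}\nu_t(\phi)^2\geq0.$$
\end{theorem}
{\bf Proof.} Apply (\ref{E:pointHR}) with $p=m$ to the harmonic representative of $\phi Z$. By (\ref{E:Z}),
$$\|\phi Z\|^2_{s,t}\leq(-1)^kn!\,V(\phi^2\Theta)+c_N\|D\phi Z+tC_0\phi Z\|^2_{s,t}.$$
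Let $s\to\infty$. Since $\nu_t(C_0\phi)=0$ by Lemma \ref{L:nu}(1), we get
$$\nu_t(\phi)^2\leq(-1)^kn!\,V(\phi^2\Theta)+c_N\,\nu_t(D\phi)^2.$$
Now let $t\to\infty$ and use Lemma \ref{L:vanish}. \qed

\begin{theorem}\label{T:equality}
Assume that $B\preceq C_0$ and $\phi C_0\Theta\equiv0$.

(a) $V(\phi^2\Theta)=0$ if and only if $\phi\Theta\equiv0$.

(b) If also $B\preceq C_l$ for $1\leq l\leq r$, then $\phi\Theta\equiv0$ if and only if $\phi\equiv0$.
\end{theorem}
{\bf Proof.} The `if' parts are obvious. The normal cones of $C_0$ have dimension at most $1$, so Theorem \ref{T:ineq} applies.

(a) Assume $V(\phi^2\Theta)=0$. Then $\nu_t(\phi)\to0$. Put $D_t=D+tC_0$, so that $\Om_{s,t}Z=D_tZ$. By (\ref{E:pointHR}) with $p=r$, and by (\ref{E:Z}),
$$\|Z\|^2_{s,t}\lesssim V(D_t^{2k}\Theta)+\|D_t^{2k+1}Z\|^2_{s,t}.$$
We have $D_t^{2k+1}\Theta\equiv0$ for reasons of degree. So Lemma \ref{L:nu}(1) gives $\nu_t(1)\lesssim t^k$.

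Let $\psi=M_1\cdots M_k$, where the $M_j$ have smooth support functions. A small multiple of each $M_j$ is a summand of $C_0$. By (\ref{E:opnorm}) the operator $M_j$ has norm $\lesssim_{M_j}1/t$, so $\nu_t(\psi)\lesssim_\psi1$. By (\ref{E:Z}),
$$n!\,|V(\phi\psi\Theta)|\leq\nu_t(\phi)\,\nu_t(\psi)\to0.$$
Since such bodies $M_j$ are dense, $\phi\Theta\equiv0$.

(b) Assume $\phi C_1\Theta'\equiv0$, where $B\preceq C_1$ and $\Theta'$ is a product of $r-1$ arbitrary bodies. Let $M$ have a smooth support function, and write $C_1=aM+M'$ with $a>0$ and a convex body $M'$. Apply Theorem \ref{T:ineq} with $C_1$ in the role of $C_0$. It shows that both $(-1)^kV(\phi^2\Theta'M)$ and $(-1)^kV(\phi^2\Theta'M')$ are non-negative. As $V(\phi^2\Theta'C_1)=0$, both vanish. By (a), $\phi\Theta'M\equiv0$, and by continuity this holds for every convex body $M$. In this way we replace $C_1,\dots,C_r$ one after another with arbitrary bodies. Hence $\phi\equiv0$. \qed

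\begin{theorem}\label{T:converse}
If $C_0\subset\RR^n$ has a normal cone of dimension at least $4$, then there are convex bodies for which (\ref{E:meas}) holds and (\ref{E:alesker}) fails.
\end{theorem}
{\bf Proof.} Choose a four-dimensional subspace $E$ such that the intersection of the cone with $E$ has an interior point $e$ relative to $E$, with $|e|=1$. Let $C_1,\dots,C_{n-4}$ be segments spanning $E^\perp$. By (\ref{E:proj}), mixed volumes involving $\Theta=C_1\cdots C_{n-4}$ are a fixed positive multiple of the mixed volumes of the projections to $E$.

Let $f\ne0$ be a smooth homogeneous function on $E$, supported in a small conic neighborhood of $e$ on which $h_{C_0}$ is linear. We take its restriction $f_0$ to the affine hyperplane $e+e^\perp\subset E$ to be radial about $e$. For small $a>0$ let $K_1,K_2\subset E$ have support functions $|x|\pm af$ on $E$, and let $L_1=L_2=B\cap E$. In mixed volumes in $E$ the polynomial $\phi=K_1K_2-L_1L_2$ can be replaced with $-a^2f^2$.

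Let $M\subset E$ have a smooth support function. The signed measure $S_E(f,f,M,\cdot)$ is supported where $h_{C_0}$ is linear, and it annihilates linear functions. Hence $V_E(f,f,M,C_0|E)=0$. By density $\phi C_0\Theta\equiv0$, which is (\ref{E:meas}). On the other hand, $V(\phi^2\Theta)$ is a positive multiple of
$$4V_E(f,f,f,f)=\int_{\RR^3}f_0\det\nabla^2f_0=4\pi\int_0^\infty f_0f_0''(f_0')^2d\rho=-\frac{4\pi}3\int_0^\infty(f_0')^4d\rho<0,$$
where $\rho$ is the radial variable. \qed

\begin{remark}\label{R:null}
Let $C_0\subset\RR^4$ be the product of a square and a disk. Its normal cones have dimension at most $3$, and some of them span a hyperplane $E$. Let $f\neq 0$ be a smooth homogeneous function on $E$ supported inside such a cone. Let $K_1=L_1$ be a segment orthogonal to $E$, and let $K_2,L_2\subset E$ have support functions $|x|+af$ and $|x|$, with $a>0$ small. As above, (\ref{E:meas}) holds. Equality holds in (\ref{E:alesker}), because every term contains the segment twice. However $K_1K_2-L_1L_2\not\equiv0$, since $f$ is not linear. Thus Theorem \ref{T:main}(2) needs a stronger assumption than part (1).
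\end{remark}
\end{paragraphlist}

\end{document}
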